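# An exact formula for quantum transport in one-dimensional quasicrystals and quasi-periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the time-averaged moments of a spreading wavepacket, up to a factor $t^{o(1)}$, for every phase and every moment. The result covers all primitive substitution potentials, and all Sturmian and analytic one-frequency potentials with frequency of Roth type. The $p$-th moment is $\int\gamma(E+i/t)^{-p}d\mu(E)$, where $\gamma$ is the Lyapunov exponent and $\mu$ is the spectral measure. We deduce Piéchon's multifractal formula for quasicrystals and for the critical almost Mathieu operator. For the latter, the mean displacement is at most diffusive. For the Fibonacci Hamiltonian we compute all phase-averaged transport exponents, at every coupling and without time averaging. For the Thue–Morse Hamiltonian all transport exponents equal one.

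## 1. Introduction

### Setting

Let $(H_\omega u)(n)=u(n+1)+u(n-1)+V_\omega(n)u(n)$ on $\ell^2(\mathbb Z)$. We consider two classes of potentials.

**Class S.** Here $V_\omega=\omega$ ranges over a subshift $\Omega$ with a finite real alphabet, in which every word of length $N$ occurs in every word of length $R(N)=N^{1+o(1)}$. The subshift is *linearly repetitive* if one can take $R(N)=C_0N$. Primitive substitution subshifts are linearly repetitive [Du]. Examples are the Fibonacci, period doubling, Thue–Morse and Rudin–Shapiro subshifts.

**Class Q.** Here $V_\omega(n)=v(\omega+n\alpha)$ with $\omega\in\Omega=\mathbb R/\mathbb Z$. The function $v$ is real analytic and $\alpha$ is of *Roth type*: its continued fraction denominators satisfy $\log q_{k+1}/\log q_k\to1$.

Almost every $\alpha$ is of Roth type, and Sturmian potentials with such a frequency belong to class S.

Fix an ergodic measure on $\Omega$, with expectation $\mathbb E$. Let $\Sigma$ be the common spectrum of the $H_\omega$, let $\mu_\omega$ be the spectral measure of $\delta_0$, and let $\nu=\mathbb E\mu_\omega$ be the density of states. By the Thouless formula, the Lyapunov exponent is $\gamma(z)=\int\log|z-x|\,d\nu(x)\ge0$. For $p>0$ put
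$$M^p_\omega(t)=\sum_n(1+|n|)^p\,|(e^{-itH_\omega}\delta_0)(n)|^2,\qquad \tilde M^p_\omega(t)=\frac2t\int_0^\infty e^{-2s/t}M^p_\omega(s)\,ds .$$
The transport exponents $\beta^\pm_\omega(p)$ are the upper and lower limits of $\log M^p_\omega(t)/(p\log t)$ as $t\to\infty$. We define $\tilde\beta^\pm_\omega$, $\beta^\pm_{\rm av}$ and $\tilde\beta^\pm_{\rm av}$ in the same way from $\tilde M^p_\omega$, $\mathbb EM^p_\omega$ and $\mathbb E\tilde M^p_\omega$. All are nondecreasing in $p$.

We write $A\lessapprox B$ if, for every $\eta>0$, we have $A\le t^\eta B$ for all large $t$, uniformly in the phase and the energy. We write $A\approx B$ if $A\lessapprox B\lessapprox A$.

### Previous results

Damanik and Tcheremchantsev [DT1] derived lower bounds on $\tilde\beta^-_\omega(p)$ from transfer matrix bounds. They treated the Fibonacci, period doubling and Thue–Morse models, obtaining $\tilde\beta^-_\omega(p)\ge1-1/p$ for the last. They later proved upper bounds for the Fibonacci model [DT2, DT3]. Damanik, Gorodetski and Yessen [DGY] computed the Fibonacci limit $\tilde\alpha_u=\lim_{p\to\infty}\tilde\beta^\pm_\omega(p)$ at every coupling.

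Exact exponents at finite $p$ are known for certain sparse potentials [T] and random polymer models [JS]. To my knowledge, none was known for the three models of [DT1].

From an approximate renormalization of the Fibonacci chain, Piéchon [P] predicted that the phase-averaged exponent is $D_\nu(1-p)$, where
$$D^\pm_\nu(q)={\lim_{r\to0}}^{\pm}\ \frac{\log\int\nu(B(E,r))^{q-1}d\nu(E)}{(q-1)\log r}.$$
Here $\lim^\pm$ denotes the upper or lower limit. For the critical almost Mathieu operator, $v(x)=2\cos2\pi x$, Bellissard, Guarneri and Schulz-Baldes [BGS] proved the corresponding lower bound for $p<1$. Related results for Julia matrices are in [BS]. I know of no earlier sub-ballistic power-law upper bound for the critical almost Mathieu operator.

### New results

**Theorem A.** *In classes S and Q, for every $p>0$ and uniformly in $\omega\in\Omega$,*
$$M^p_\omega(t)\ \lessapprox\ \tilde M^p_\omega(t)\ \approx\ \int\gamma(E+i/t)^{-p}\,d\mu_\omega(E).$$

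In particular, $\nu$ alone determines $\tilde\beta^\pm_{\rm av}(p)$.

**Theorem B (Piéchon's formula).** *In class S, and for the critical almost Mathieu operator with $\alpha$ of Roth type, $\gamma(E+i/t)\approx\nu(B(E,1/t))$ for $E\in\Sigma$. Moreover*
$$\tilde\beta^\pm_{\rm av}(p)=D^\pm_\nu(1-p)\qquad\text{for all }p>0,$$
*and $\tilde\beta^+_{\rm av}(1)$, $\tilde\beta^-_{\rm av}(1)$ are the upper and lower box dimensions of $\Sigma$.*

For the critical almost Mathieu operator, the spectral covers of Becker, Jitomirskaya and Krasovsky [BJK1, BJK2] give $\overline{\dim}_B\Sigma\le1/2$ for $\alpha$ of Roth type. Qu and Wang [QW] prove $\dim_H\Sigma\ge d_0$ for almost every $\alpha$, with an absolute constant $d_0>0$. These recent preprints, together with Theorems A and B, give anomalous transport.

**Corollary C.** *For the critical almost Mathieu operator with $\alpha$ of Roth type,*
$$\beta^+_{\rm av}(p)\le\max\Big(\frac12,\ 1-\frac1{2p}\Big).$$
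*The same bound holds for $\beta^+_\omega(p)$ for almost every $\omega$. For almost every $\alpha$, we have $d_0\le\tilde\beta^\pm_{\rm av}(1)\le1/2$.*

The Fibonacci potentials are $\lambda\chi_{[1-\alpha,1)}(n\alpha+\theta \bmod 1)$, where $1/\alpha=\varphi=(1+\sqrt5)/2$. Let $T(x,y,z)=(2xy-z,x,y)$ be the trace map. Let $\Lambda_\lambda$ be its hyperbolic set of bounded orbits on the surface $x^2+y^2+z^2-2xyz=1+\lambda^2/4$. Let $\mathcal P(s)$ be the topological pressure of $-s\log\|DT|_{E^u}\|$ on $\Lambda_\lambda$.

**Theorem D (Fibonacci).** *Let $\lambda>0$.*

1. *For every phase and every $p>0$, we have $M^p_\omega(t)\approx\int\nu(B(E,1/t))^{-p}d\mu_\omega(E)$, with no time averaging.*
2. *We have $\beta^\pm_{\rm av}(p)=\tilde\beta^\pm_{\rm av}(p)=\beta(p)$, where $\beta(p)$ is the unique solution of*
$$\mathcal P\big(p\,\beta(p)\big)=(1-p)\log\varphi .$$
*The function $\beta$ is real analytic and strictly increasing, with $\beta(0+)=\dim_H\nu$, $\beta(1)=\dim_H\Sigma$ and $\beta(\infty)=\tilde\alpha_u$.*
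3. *For almost every phase, $\dim_H\nu\le\beta^\pm_\omega(p)\le\beta(p)$ for all $p$. Hence $\lim_{p\to0}\beta^\pm_\omega(p)=\dim_H\nu$.*

Part 1 identifies both $\beta^+_\omega(p)$ and $\beta^-_\omega(p)$ for each individual phase. We do not prove that these two numbers coincide.

**Theorem E.** *For a linearly repetitive subshift, $\underline{\dim}_B\Sigma=1$ if and only if $M^p_\omega(t)\approx t^p$ for all $p>0$, uniformly in $\omega$.*

A recent preprint of Liu and Lv [LL] proves $\dim_H\Sigma=1$ for the Thue–Morse Hamiltonian at every coupling. Given that result, Theorem E yields $\beta^\pm_\omega(p)=1$ for every coupling, phase and $p$, although the spectrum has measure zero.

The proofs use a length scale introduced by Killip, Kiselev and Last [KKL], building on Jitomirskaya and Last [JL]. The starting point is that in classes S and Q this scale is essentially the same everywhere on the lattice. This gives resolvent decay beyond the scale. A pigeonhole argument then excludes decay much before it. Time averaging is removed by a separate argument in §5.

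## 2. The length scale

Let $K=1+\sup_\omega\|H_\omega\|$. All real energies below lie in $[-K,K]$. Lattice intervals $J$ have at least two points, $J^\circ$ is $J$ without its endpoints, and $\|f\|_J=\|1_Jf\|$. We write $G(z)=(H_\omega-z)^{-1}$ and often omit $\omega$. Constants never depend on $\omega$, $E$ or $t$.

Consider the quadratic form $Q_J(u)=\|u\|_J^2$ on the two-dimensional space of solutions of $Hu=Eu$. Put
$$\tau_J=\tau_J(E,\omega)=\sqrt{\det Q_J},$$
computed in a real basis of Wronskian $\pm1$. Let $s(\cdot,m)$ be the solution with $s(m,m)=0$ and $s(m+1,m)=1$. Then $s$ is antisymmetric, and Lagrange's identity gives
$$\tau_J^2=\sum_{m,n\in J,\ m<n}s(n,m)^2 .$$
So $\tau_J$ depends only on $E$ and the potential on $J$. We use three elementary properties.

**(a)** If $J_1,\dots,J_k\subset J$ are disjoint, then $\tau_J\ge\sum\tau_{J_i}$, by Minkowski's determinant inequality. If $|J|=2$, then $\tau_J=1$. By the difference equation, adding one site to $J$ multiplies $Q_J$, and hence $\tau_J$, by at most a constant $C_1$.

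**(b)** If $J\subset J'$, every solution satisfies $\|u\|_{J'}\le(\tau_{J'}/\tau_J)\|u\|_J$. Indeed, both eigenvalues of $Q_{J'}$ relative to $Q_J$ are at least $1$, and their product is $(\tau_{J'}/\tau_J)^2$.

**(c)** Let $f$ be any sequence, and let $u$ be the solution agreeing with $f$ at $a,a+1\in J$. Then
$$\|f-u\|_J\le\tau_J\|(H-E)f\|_{J^\circ}.$$
To see this, put $h=(H-E)f$. Then $(f-u)(n)$ equals $\sum_{a<m<n}s(n,m)h(m)$ for $n>a$, and $-\sum_{n<m\le a}s(n,m)h(m)$ for $n\le a$. This kernel has Hilbert–Schmidt norm at most $\tau_J$.

In particular, if $(H-z)f=0$ on $J^\circ$ and $\rho=|z-E|\tau_J$, then
$$(1-\rho)\|f\|_J\le\|u\|_J\le(1+\rho)\|f\|_J. \tag{1}$$

Let $\tau^+(E,N)$ and $\tau^-(E,N)$ be the maximum and minimum of $\tau_J(E,\omega)$ over all $\omega$ and all $J$ of length $N$.

**Lemma 1.** *In both classes there is a nondecreasing integer function $R$ with $N\le R(N)=N^{1+o(1)}$ such that, for all $E$, all $N\ge2$ and all integers $k\ge1$,*
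$$\tau^-(E,kR(N))\ge k\,\tau^+(E,N). \tag{2}$$

*Proof.* By (a) it suffices to treat $k=1$. In class S this follows from the definition.

In class Q, put $F(\omega)=\tau_{[1,N]}(E,\omega)^2\ge1$. This function extends analytically to a fixed strip, where $|F|\le e^{CN}$. It therefore differs by at most $1/8$ from a real trigonometric polynomial of degree at most $C'N$. By Bernstein's inequality, $F\ge\frac14\max F$ on an arc of length $c/N$.

Let $q$ be the least continued fraction denominator exceeding $2N/c$. Then $q=N^{1+o(1)}$, and any $q$ consecutive orbit points meet the arc. So every interval of length $N+q$ has $\tau\ge\frac12\tau^+(E,N)$. By (a) we may take $R(N)=2(N+q)$. ∎

Similar polynomial arguments are used in [DT2, JM] for positive Lyapunov exponent.

For $t\ge1$ define
$$L(E,t)=\min\{N:\tau^+(E,N)>t\},\qquad \ell(E,t)=R(L(E,t)).$$
By (a), $3\le L\le4t$. Hence $\ell\approx L$. By (2),
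$$\tau_J\le t/k\quad\text{whenever}\quad kR(|J|)<L(E,t). \tag{3}$$
Call $J$ a *$t$-block* if $t<\tau_J\le C_1t$. By (2) and (a), every interval of length $\ell(E,t)$ contains a $t$-block.

**Lemma 2.** *If $|E-E'|\le b/t$ and $A\ge1$, then $L(E',At)\le C_bA\,\ell(E,t)$.*

*Proof.* For some $\omega$ there is a $t$-block $J$ of length $L(E,t)$. Parametrize solutions by their values at the first two sites of $J$. Then (1) gives $Q_J(E)\le(1+bC_1)^2Q_J(E')$. Hence $\tau^+(E',L(E,t))\ge c_bt$, and we apply (2). ∎

Thus $L(E',t')\approx L(E,t)$ whenever $t'\asymp t$ and $|E-E'|=O(1/t)$. We use this without further comment.

**Lemma 3.** *Let $f$ be supported in $[a,b]$, and let $g=G(E\pm i/t)f$. Then for $N\ge0$,*
$$\|1_{\{\operatorname{dist}(\cdot,[a,b])>N\}}\,g\|\le Ce^{-cN/\ell(E,t)}\|g\|.$$

*Proof.* Put $m(n)=\sum_{k>n}|g(k)|^2$. For $n\ge b$, Green's identity gives
$$\big|\operatorname{Im}\big(g(n)\overline{g(n+1)}\big)\big|=m(n)/t.$$
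Let $J=[n,n']$ be a $t$-block with $n\ge b$. Let $u$ be the solution at $E$ agreeing with $g$ at $n,n+1$. The real and imaginary parts of $u$ have Wronskian $\pm m(n)/t$. By (1),
$$(1+C_1)^2\|g\|_J^2\ge\|u\|_J^2\ge2\|\operatorname{Re}u\|_J\|\operatorname{Im}u\|_J\ge2\tau_Jm(n)/t\ge2m(n').$$
Hence $m(n-1)=\|g\|_J^2+m(n')\ge(1+c)m(n')$. So $m$ drops by a fixed factor across every interval of length $\ell$ to the right of $b$. The left side is symmetric. ∎

**Lemma 4.** $\gamma(E+i/t)\approx1/L(E,t)$.

*Proof.* Let $z=E+i/t$. On the right half-line, $G(z)\delta_0$ is a nonzero solution that decays at rate at least $c/\ell$. Transfer matrices are unimodular, so $\gamma(z)\ge c/\ell$.

Conversely, let $|J|=L(E,t/2)-1$, so that $\tau_J\le t/2$. Let $J_0$ consist of the first two sites of $J$. By (1) and (b), every solution $f$ at $z$ satisfies $\|f\|_J\le t\|f\|_{J_0}$. So all transfer matrices over $|J|-2$ steps have norm at most $t$. This gives $(L(E,t/2)-3)\gamma(z)\le\log t$. Since $\gamma(z)\le C$, the lemma follows. ∎

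## 3. Proof of Theorem A

Fix $p$, and put
$$Z(t)=\int L(E,t)^p\,d\mu(E),\qquad \hat Z(t)=\frac1t\int_{-K}^KL(E,t)^p\,\|G(E+i/t)\delta_0\|^2\,dE.$$
By Lemma 4 it suffices to prove
$$M^p\lessapprox Z,\qquad \tilde M^p\approx\hat Z\approx Z. \tag{4}$$
Write $\psi_t=e^{-itH}\delta_0$ and $W(N,t)=\sum_{|n|>N}|\psi_t(n)|^2$.

### Upper bound

We claim that for all $\eta,A>0$ and $N\ge1$,
$$W(t^{3\eta}N,t)\le2\mu\{E:L(E,t)>N\}+C_{\eta,A}t^{-A}. \tag{5}$$

Let $F=\{E\in\Sigma:L(E,t)\le N\}$. Choose a smooth function $0\le\chi\le1$ that equals $1$ on $F$, is supported within distance $1/t$ of $F$, and satisfies $|\chi^{(j)}|\le C_jt^j$. Put $f(x)=\chi(x)e^{-itx}$. Then
$$\|\psi_t-f(H)\delta_0\|^2\le\mu\{L>N\}.$$

Fix a smooth $\vartheta$ supported in $[-1,1]$ and equal to $1$ near $0$. Put
$$\tilde f(x+iy)=\vartheta(ty)\sum_{j\le m}f^{(j)}(x)\frac{(iy)^j}{j!}.$$
Then $|\bar\partial\tilde f|\le C_mt^{m+1}|y|^m$, and the Helffer–Sjöstrand formula reads
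$$f(H)\delta_0=\frac1\pi\int\bar\partial\tilde f(x+iy)\,G(x+iy)\delta_0\,dx\,dy.$$
The region $|y|\le t^{-1-\eta}$ contributes at most $C_mt^{1-m\eta}$ in norm. On the rest of the support, Lemma 2 gives $\ell(x,1/|y|)\le Ct^{2\eta}N$. By Lemma 3, that region contributes at most $C_mt\,e^{-ct^\eta}$ on $\{|n|>t^{3\eta}N\}$. Taking $m$ large proves (5).

The power series of $e^{-itH}$ gives $|\psi_t(n)|\le Ce^{-|n|}$ for $|n|\ge e^2Kt$. Multiply (5) by $N^p$, take $A>p$, and sum over dyadic $N\le e^2Kt$. This gives $M^p(t)\le Ct^{3p\eta}Z(t)$, so $M^p\lessapprox Z$.

The function $Z$ is nondecreasing. By Lemma 2, $Z(At)\lessapprox A^pZ(t)$ uniformly in $A\ge1$. Averaging in time therefore gives $\tilde M^p\lessapprox Z$.

### Lower bound

Let $g=G(E+i/t)\delta_0$ and $L=L(E,t)$. We claim that
$$\sum_n(1+|n|)^p|g(n)|^2\gtrapprox L^p\|g\|^2. \tag{6}$$

Fix an integer $k\ge2$ and put $\eta=1/k$. If $L\le t^{2\eta}$, the left side of (6) is at least $t^{-2p\eta}L^p\|g\|^2$. Otherwise put
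$$N_j=2\lfloor Lt^{-j\eta^2}\rfloor,\qquad 1\le j\le k+1.$$
For large $t$ we have $2R(N_1)<L$ and $R(N_{j+1})\le N_j/2$. By (3),
$$1\le\tau^+(E,N_{k+1})\le\dots\le\tau^+(E,N_1)\le t/2.$$
Hence $\tau^+(E,N_j)\le t^\eta\tau^+(E,N_{j+1})$ for some $j\le k$.

Put $N=N_j\ge Lt^{-\eta}$, $J'=[0,N)$ and $J=[N/2,N)$. Then $\tau_{J'}\le t/2$, and $\tau_{J'}\le t^\eta\tau_J$ by (2). Let $u$ be the solution at $E$ agreeing with $g$ at two adjacent sites of $J$. Apply (1) on $J'$, then (b), then (1) on $J$:
$$\|g\|_{J'}\le2\|u\|_{J'}\le2t^\eta\|u\|_J\le3t^\eta\|g\|_J.$$
The same holds to the left of the origin. Therefore
$$\|g\|^2\le Ct^{2\eta}\sum_{|n|\ge N/2}|g(n)|^2.$$
Since $k$ is arbitrary, (6) follows.

As in [KKL, DT1], Parseval's identity gives
$$\tilde M^p(t)=\frac1{\pi t}\int_{\mathbb R}\sum_n(1+|n|)^p\,|(G(E+i/t)\delta_0)(n)|^2\,dE.$$
By (6), $\tilde M^p\gtrapprox\hat Z$. Finally,
$$\|G(E+i/t)\delta_0\|^2=\int\frac{d\mu(x)}{(E-x)^2+t^{-2}}.$$
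Restricting the resulting double integral to $|E-x|\le1/t$ gives $\hat Z\gtrapprox Z$. This proves (4) and Theorem A. ∎

By Markov's inequality and the Borel–Cantelli lemma, almost surely $Z(2^j)\le j^2\,\mathbb EZ(2^j)$ for all large $j$. Since $Z$ is monotone, for each $p$ we obtain
$$\beta^+_\omega(p)\le\tilde\beta^+_{\rm av}(p)\quad\text{for almost every }\omega. \tag{7}$$

## 4. Proof of Theorem B and Corollary C

Let $E\in\Sigma$ and $z=E+i/t$. The Thouless formula gives
$$\gamma(z)\ge\gamma(z)-\gamma(E)=\frac12\int\log\Big(1+\frac1{t^2(E-x)^2}\Big)d\nu(x)\ge\frac{\log2}2\,\nu(B(E,1/t)).$$
By Lemma 4, it remains to show that $\nu(B(E,1/t))\gtrapprox1/L(E,t)$.

Write $G_\omega=(H_\omega-z)^{-1}$. Partition $\mathbb Z$ into consecutive intervals $B_j$ of length $\ell=\ell(E,t)$. By Lemma 3,
$$\|1_{B_i}G_\omega1_{B_j}\|\le Ce^{-c|i-j|}\|G_\omega1_{B_j}\|. \tag{8}$$
The Schur test gives $t=\|G_\omega\|\le C\sup_j\|G_\omega1_{B_j}\|$. After shifting $\omega$, we find a unit vector $h$ supported in $[0,\ell)$ with $\|G_\omega h\|\ge2c_0t$, where $c_0>0$ is a constant.

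**Claim.** *There is a set $\mathcal U\subset\Omega$, which every orbit visits within $N_*\lessapprox L(E,t)$ steps, such that $\|G_{\omega'}h\|\ge c_0t$ for all $\omega'\in\mathcal U$.*

*Class S.* Let $\mathcal U$ consist of the sequences that agree with $\omega$ on $|n|\le C_2\ell\log t$. We have
$$G_{\omega'}h-G_\omega h=G_{\omega'}(V_\omega-V_{\omega'})G_\omega h.$$
By Lemma 3, this has norm at most $c_0t$ when $C_2$ is large. The bound on $N_*$ is the repetitivity assumption.

*Critical almost Mathieu operator.* We use Aubry duality. Write $e(x)=e^{2\pi ix}$, and let $X$ be the position operator. Put $(Sf)(n)=f(n+1)$ and $U=e(\omega+\alpha X)$. Then
$$H_{\omega+s}=S+S^*+e(s)U+e(-s)U^*.$$
The pairs $(S,U)$ and $(U^*,S)$ satisfy the same commutation relation. By uniqueness of the irrational rotation algebra, $S\mapsto U^*$, $U\mapsto S$ defines an isometric $*$-automorphism. It sends $H_{\omega+s}$ to $e(-sX)H_\omega e(sX)$. Hence
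$$\|G_{\omega+s}-G_\omega\|=\|[G_\omega,e(sX)]\|.$$
On $B_i\cup B_j$, the function $e(sn)$ varies by at most $2\pi|s|(1+|i-j|)\ell$. By (8) and the Schur test, the commutator has norm at most $C|s|\ell t$. So we may take for $\mathcal U$ an arc of length $c/\ell$ around $\omega$. The Roth condition bounds $N_*$ as in Lemma 1. This proves the claim.

Let $b=2/c_0$ and $P_{\omega'}=1_{B(E,b/t)}(H_{\omega'})$. For $\omega'\in\mathcal U$, the spectral theorem gives
$$c_0^2t^2\le t^2\|P_{\omega'}h\|^2+t^2/b^2,$$
so $\|P_{\omega'}h\|^2\ge3c_0^2/4$. Translating $h$, we obtain
$$\sum_{n=0}^{N_*+\ell}\langle\delta_n,P_{\omega'}\delta_n\rangle\ge3c_0^2/4\qquad\text{for every }\omega'\in\Omega.$$
Taking expectations gives $\nu(B(E,b/t))\gtrapprox1/L(E,t)$. Replacing $t$ by $bt$, we conclude that
$$\nu(B(E,1/t))\approx\gamma(E+i/t)\approx1/L(E,t),\qquad E\in\Sigma. \tag{9}$$

Averaging Theorem A now gives $\mathbb E\tilde M^p(t)\approx\int\nu(B(E,1/t))^{-p}d\nu(E)$. This is Piéchon's formula.

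For $p=1$, take a maximal $2/t$-separated set $\{E_j\}\subset\Sigma$. The balls $B(E_j,1/t)$ are disjoint, and the doubled balls cover $\Sigma$. By (9), each ball of either kind contributes $\approx1$ to the integral. So $\mathbb E\tilde M^1(t)\approx\#\{E_j\}$, which gives the box dimensions. ∎

*Proof of Corollary C.* By Theorem B and $\overline{\dim}_B\Sigma\le1/2$, we have $\int L\,d\nu\lessapprox t^{1/2}$. For $p\le1$, Jensen's inequality gives $\int L^pd\nu\lessapprox t^{p/2}$. For $p\ge1$, the bound $L\le4t$ gives $\int L^pd\nu\lessapprox t^{p-1/2}$. Now apply (4) and (7). The lower bound follows from $\underline{\dim}_B\Sigma\ge\dim_H\Sigma\ge d_0$. ∎

## 5. Removing the time average

Let $\mathcal I$ be the family of energy intervals $I=[j/t,(j+1)/t)$ that meet $\Sigma$. There are at most $Ct$ of them. Choose $E_I\in I\cap\Sigma$, and put $L_I=L(E_I,t)$ and $P_I=1_I(H)$.

The next lemma bounds the moment at a single time from below, unless $\mu$ concentrates near boundedly many points of each $I$.

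**Lemma 5.** *Given $p,\eta>0$, there are $D\ge1$ and $c>0$ with the following property. For every $\omega$, all large $t$ and every $\sigma>0$, there are sets $Y_I$, each a union of at most $D$ intervals of length $2t^{-1-\sigma}$, such that*
$$M^p(t)\ge c\,t^{-2p\eta-2D\sigma}\sum_{I\in\mathcal I}L_I^p\,\mu(I\setminus Y_I).$$

*Proof.* Fix an integer $m\ge(p+2)/\eta$, and let
$$\mathcal V=\{a(H)\delta_0+b(H)\delta_1:\ a,b\text{ complex polynomials of degree}<m\}.$$
Let $g_I$ be the orthogonal projection of $\psi_t$ onto
$$\operatorname{Ran}P_I\cap\mathcal V^\perp=\operatorname{Ran}P_I\ominus P_I\mathcal V.$$

*Step 1: $g_I$ is negligible near the origin.* For $j<m$, the vector $(H-E_I)^jg_I$ vanishes at $0$ and $1$. Let $J=[-N,N]$. Applying (c) $m$ times gives
$$\|g_I\|_J\le\tau_J(E_I)^m\,\|(H-E_I)^mg_I\|\le(\tau_J(E_I)/t)^m.$$
If $L_I\ge t^{2\eta}N$ and $t$ is large, this is at most $t^{-m\eta}$, by (3).

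Let $g$ be the sum of the mutually orthogonal vectors $g_I$ over all such $I$. Then
$$\|g\|^2=\langle g,\psi_t\rangle\le\|g\|\,W(N,t)^{1/2}+Ct^{1-m\eta}.$$
Hence
$$\sum_{I:\,L_I\ge t^{2\eta}N}\|g_I\|^2\le W(N,t)+2Ct^{1-m\eta}.$$
Multiply by $N^p$ and sum over dyadic $1\le N\le4t$. For the intervals with $L_I<t^{2\eta}$, use $\sum\|g_I\|^2\le1\le M^p(t)$. We obtain
$$\sum_IL_I^p\|g_I\|^2\le Ct^{2p\eta}M^p(t). \tag{10}$$

*Step 2: a lower bound for $\|g_I\|$.* For some polynomials $a,b$ of degree less than $m$,
$$g_I=P_I\big(e^{-itH}\delta_0-a(H)\delta_0-b(H)\delta_1\big).$$
Since $H$ is real,
$$\overline{g_I}=P_I\big(e^{itH}\delta_0-\bar a(H)\delta_0-\bar b(H)\delta_1\big),$$
where a bar on a polynomial conjugates its coefficients. Put $b_0=b/\sup_I|b|$ if $b\ne0$, and $b_0=1$ otherwise. The terms containing $\delta_1$ cancel in
$$\bar b_0(H)g_I-b_0(H)\overline{g_I}=P_I\Phi(H)\delta_0.$$
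Here $\Phi(E)=\bar b_0(E)e^{-itE}-b_0(E)e^{itE}+r(E)$, and $r$ is a polynomial of degree less than $2m$. Therefore
$$\int_I|\Phi|^2d\mu\le4\|g_I\|^2. \tag{11}$$

Use the variable $x=tE-j\in[0,1]$. Then $\Phi$ lies in the fixed finite-dimensional space spanned by the independent functions $x^k$ and $x^ke^{\pm ix}$, $0\le k<2m$. The coefficient of $e^{ix}$ in $\Phi$ has sup norm $1$ on $[0,1]$. By equivalence of norms,
$$\Phi_*:=\max_{[0,1]}|\Phi|\ge c_m,\qquad \max_{x\in\mathbb C,\,|x|\le10}|\Phi|\le C_m\Phi_*.$$
By Jensen's formula, $\Phi$ has at most $D=D(m)$ zeros $\zeta_i$ in $|x|\le3$, counted with multiplicity.

Consider $\Phi/(\Phi_*\prod(x-\zeta_i))$. It is bounded by $C_m$ on $|x|\le10$ and has no zeros in $|x|\le3$. Its modulus is at least $4^{-D}$ at some point of $[0,1]$. By Harnack's inequality, its modulus is bounded below on all of $[0,1]$ by a positive constant depending only on $m$.

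So $|\Phi(x)|\ge ct^{-D\sigma}$ whenever $x\in[0,1]$ and $|x-\operatorname{Re}\zeta_i|>t^{-\sigma}$ for all $i$. The excluded intervals define $Y_I$. Now combine (10) and (11). ∎

For the rest of this section the subshift is linearly repetitive, with $R(N)=C_0N$ and $C_0$ an integer. For $\sigma\in(0,1]$ and $\kappa>0$ put
$$\mathcal G=\mathcal G(t,\sigma,\kappa)=\{E\in\Sigma:\ L(E,t^{1+\sigma})\ge t^\kappa L(E,t)\}.$$

**Lemma 6.** *There is $\varepsilon=\varepsilon(\kappa)>0$ such that, for large $t$ and $E\in\mathcal G$,*
$$\mu\{x:|x-E|\le2t^{-1-\sigma}\}\le Ct^{-2-2\varepsilon}\,\|G(E+i/t)\delta_0\|^2.$$

*Proof.* Let $P$ be the spectral projection onto this energy interval. Put
$$A=3C_0+1,\qquad N=\lceil t^{\kappa/4}L(E,t)\rceil,\qquad k=\Big\lfloor\frac{\kappa\log t}{4\log A}\Big\rfloor,\qquad J_j=[-A^jN,A^jN].$$
Then $|J_k|\le6t^{-\kappa/2}L(E,t^{1+\sigma})$. By (3), $\tau_{J_k}\le Ct^{1+\sigma-\kappa/2}\le t^2$. Hence at least half of the ratios $\rho_j=\tau_{J_{j+1}}/\tau_{J_j}$, $0\le j<k$, are at most $t^{4/k}\le C_\kappa$.

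The right component $J'_j$ of $J_{j+1}\setminus J_j$ has length at least $R(|J_j|)$. So $\tau_{J'_j}\ge\tau_{J_j}$. By (b), every solution $u$ at $E$ satisfies $\|u\|_{J'_j}\ge\rho_j^{-1}\|u\|_{J_{j+1}}$. Thus
$$\|u\|_{J_j}^2\le(1-\rho_j^{-2})\|u\|^2_{J_{j+1}}.$$
Multiplying over $j$ gives $\|u\|_{J_0}\le Ct^{-\varepsilon}\|u\|_{J_k}$ for some $\varepsilon\in(0,\kappa/2]$.

Let $f\in\operatorname{Ran}P$ be a unit vector. By (c), some solution $u$ satisfies $\|f-u\|_{J_k}\le Ct^{-\kappa/2}$. Hence $\|f\|_{J_0}\le Ct^{-\varepsilon}$. This shows that $\|P1_{J_0}\|=\|1_{J_0}P\|\le Ct^{-\varepsilon}$.

Let $g=G(E+i/t)\delta_0$. By Lemma 3, the part of $g$ outside $J_0$ has norm at most $Ce^{-ct^{\kappa/4}}\|g\|$. Therefore
$$\|P\delta_0\|=\|(H-E-i/t)Pg\|\le3t^{-1}\|Pg\|\le Ct^{-1-\varepsilon}\|g\|.\qquad∎$$

**Proposition 7.** *Suppose that for every $\sigma\in(0,1]$ there is $\kappa>0$ with $\int_{\mathcal G}L(E,t)^pd\mu\gtrapprox Z(t)$. Then $M^p\approx Z$.*

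*Proof.* Fix $\eta\in(0,1)$, take $D$ from Lemma 5, and put $\sigma=\eta/D$. The norm $\|G(E+i/t)\delta_0\|$ varies by at most a factor $2$ on each $I$. The set $\mathcal G\cap I\cap Y_I$ is covered by at most $D$ intervals of the kind in Lemma 6, centered in $\mathcal G\cap I$. So
$$\mu(\mathcal G\cap I\cap Y_I)\le Ct^{-1-2\varepsilon}\int_I\|G(E+i/t)\delta_0\|^2dE.$$
Summing and using (4),
$$\sum_IL_I^p\,\mu(\mathcal G\cap I\cap Y_I)\lessapprox t^{-2\varepsilon}\hat Z\approx t^{-2\varepsilon}Z.$$
By hypothesis, $\sum_IL_I^p\mu(\mathcal G\cap I)\gtrapprox Z$. Subtracting gives $\sum_IL_I^p\mu(I\setminus Y_I)\gtrapprox Z$.

Lemma 5 now gives $M^p\gtrapprox t^{-(2p+2)\eta}Z$, and $\eta$ is arbitrary. The reverse inequality is in (4). ∎

## 6. Proof of Theorem D

We use the following known facts, valid for every $\lambda>0$.

- The set $\Lambda_\lambda$ is a locally maximal transitive hyperbolic set of entropy $\log\varphi$ ([C]; see [DGY]).
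- The spectrum corresponds to the intersection of the line $E\mapsto(\frac{E-\lambda}2,\frac E2,1)$ with the stable lamination of $\Lambda_\lambda$. This intersection is transversal, and $\Sigma$ is a dynamically defined Cantor set with $\dim_B\Sigma=\dim_H\Sigma$ [DGY, Theorems 1.1 and 1.5].
- On each Markov piece, $\nu$ is a multiple of the projection, along stable leaves, of the measure of maximal entropy ([DG, DGY]; see [D, §7]).
- The measure $\nu$ is exact-dimensional. Moreover
$$\dim_H\nu=\frac{\log\varphi}{\chi_0}<\frac{\log\varphi}{\chi_{\min}}=\tilde\alpha_u .$$
Here $\chi_0$ is the unstable Lyapunov exponent of the measure of maximal entropy, and $\chi_{\min}$ is the infimum of the unstable exponents of periodic orbits [DGY, Theorems 1.4, 1.6 and 1.8].

The Markov partition divides $\Sigma$ into nested cylinders $w$, of generation $|w|$. Bounded distortion and the Gibbs property [Bo, PT] give the standard estimates:

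- The diameter of a cylinder is comparable to that of its parent, and is at most a constant times its distance from the rest of $\Sigma$.
- Diameters decrease uniformly exponentially along descendants.
- We have $\nu(w)\asymp\varphi^{-|w|}$.
- For each $s$ there is a probability measure $m_s$ on $\Sigma$ with $m_s(w)\asymp(\operatorname{diam}w)^se^{-|w|\mathcal P(s)}$.

Let $w(E,t)$ be the first cylinder containing $E$ whose diameter is less than $1/t$. These estimates give
$$\nu(B(E,1/t))\asymp\varphi^{-|w(E,t)|},\qquad |w(E,At)|\ge|w(E,t)|+c\log A-C\quad(A\ge1). \tag{12}$$

**Part 1.** By (9) and (12), there is $a>0$ with $L(E,t^{1+\sigma})\gtrapprox t^{a\sigma}L(E,t)$ on $\Sigma$. So $\mathcal G(t,\sigma,a\sigma/2)=\Sigma$ for large $t$. Apply Proposition 7 and (9).

**Part 2.** The function $\mathcal P$ is real analytic and convex, with $\mathcal P'\le-c<0$ and $\mathcal P(0)=\log\varphi$. So $\mathcal P(s)=(1-p)\log\varphi$ has a unique solution $s=s(p)>0$. It is analytic in $p$ and increases from $0$ to $\infty$.

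For fixed $t$, the cylinders $w(E,t)$ partition $\Sigma$ and have diameter $\asymp1/t$. Summing over them,
$$\int\nu(B(E,1/t))^{-p}d\nu\asymp\sum_w\varphi^{-(1-p)|w|}\asymp t^s\sum_wm_s(w)=t^s.$$
By Part 1 and Theorem B, all four phase-averaged exponents equal
$$\beta(p)=\frac sp=\frac{s\log\varphi}{\mathcal P(0)-\mathcal P(s)}.$$

The quotient $(\mathcal P(0)-\mathcal P(s))/s$ tends to $-\mathcal P'(0)=\chi_0$ as $s\to0$. By the variational principle and the density of periodic measures, it tends to $\chi_{\min}$ as $s\to\infty$. This gives $\beta(0+)$ and $\beta(\infty)$.

Since $\chi_0\ne\chi_{\min}$, the analytic convex function $\mathcal P$ is not affine, and so it is strictly convex. Hence $\beta$ is strictly increasing. Theorem B gives $\beta(1)=\dim_B\Sigma=\dim_H\Sigma$.

**Part 3.** The upper bound follows from (7) for rational $p$. It extends to all $p$ by monotonicity and the continuity of $\beta$.

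For the lower bound, put $d=\dim_H\nu$. Then $\log\nu(B(E,r))/\log r\to d$ for $\nu$-almost every $E$. Since $\nu=\mathbb E\mu_\omega$, for almost every $\omega$ this holds $\mu_\omega$-almost everywhere. For such $\omega$, every $\eta>0$ and all large $t$,
$$\int\nu(B(E,1/t))^{-p}d\mu_\omega\ge\tfrac12t^{p(d-\eta)}.$$
Now apply Part 1. ∎

## 7. Proof of Theorem E

If $M^1_\omega(t)\approx t$ uniformly in $\omega$, then Theorem B gives $\underline{\dim}_B\Sigma=1$. For the converse we must pass from the density of states to every individual phase. The idea is that almost linear growth of $\tau$ forces near-equality in Minkowski's inequality at most scales.

**Lemma 8.** *Let the subshift be linearly repetitive. For every $\theta>0$ there is $\eta\in(0,\theta)$ such that, for large $t$ and every $\omega$,*
$$L(E,t)\ge t^{1-\eta}\quad\Longrightarrow\quad\|G(E+i/t)\delta_0\|^2\ge t^{1-\theta}.$$

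*Proof.* Put $h_j=2^{-j}\tau^-(E,2^j)$ for $j\ge1$. By (a), this sequence is nondecreasing and $h_1=1/2$. Fix an integer $r_0$ with $2^{r_0}\ge2C_0$. Let $k$ be the largest integer with $2^{k+r_0}<L(E,t)$. Then $2^k\ge ct^{1-\eta}$ and $h_{k+r_0}\le2t^\eta$.

Put $J_j=[0,2^j)$ and $J'_j=[2^j,2^{j+1})$. Let $a\ge b$ be the eigenvalues of $Q_{J'_j}$ relative to $Q_{J_j}$. Define $d_j\ge0$ by $e^{2d_j}=(1+a)/(1+b)$. This is the condition number of $Q_{J_{j+1}}$ relative to $Q_{J_j}$.

Put
$$x=\sqrt{(1+a)(1+b)}=\tau_{J_{j+1}}/\tau_{J_j},\qquad y=\sqrt{ab}=\tau_{J'_j}/\tau_{J_j}.$$
Since $x-y\ge1$, we have $\cosh d_j=(x^2+1-y^2)/(2x)\le x-y$. Hence
$$\tau_{J_{j+1}}\ge\tau_{J_j}\cosh d_j+\tau_{J'_j}\ge2^jh_j(1+\cosh d_j).$$

Fix an integer $r\ge1$ and let $j>r$. Every interval of length $2^{j+r_0}$ contains a copy of the word on $J_{j+1}$. The rest of that interval can be filled with disjoint intervals of length $2^{j-r}$, leaving fewer than $2^{j+1-r}$ sites. By (a),
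$$2^{j+r_0}h_{j+r_0}\ge h_{j-r}\big(2^{j+r_0}-2^{j+1}-2^{j+1-r}+2^j(1+\cosh d_j)\big).$$
With $\xi_j=\log(h_{j+r_0}/h_{j-r})\ge0$, this reads
$$\cosh d_j-1\le2^{1-r}+2^{r_0}(e^{\xi_j}-1).$$
If the second term on the right is at most the first, then $d_j\le2^{2-r/2}$. Otherwise $\xi_j\ge c_r>0$, and $d_j\le\xi_j+C\le C_r\xi_j$.

Telescoping gives $\sum_{r<j<k}\xi_j\le(r+r_0)\log(4t^\eta)$. Also $d_j\le C_r$ for $j\le r$. Therefore
$$\sum_{j<k}d_j\le2^{2-r/2}\log_2(4t)+C_r(1+\eta\log t).$$
Choose first $r$ large and then $\eta<\theta/4$ small. The sum is then at most $\frac\theta4\log t$ for large $t$.

Relative to $Q_{J_1}(u)=|u(0)|^2+|u(1)|^2$, the form $Q_{J_k}$ has determinant $\tau_{J_k}^2\ge4^{k-1}$ and condition number at most $t^{\theta/2}$. Its least eigenvalue is therefore at least $ct^{1-\theta/2}$.

Let $g=G(E+i/t)\delta_0$. Since $\tau_{J_k}\le t$, (1) gives
$$\|g\|^2\ge ct^{1-\theta/2}\big(|g(0)|^2+|g(1)|^2\big).$$
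The same argument on the left gives this bound with $g(-1)$ in place of $g(1)$. The equation $g(1)+g(-1)+(V(0)-E-i/t)g(0)=1$ shows that one of the three values is bounded below. The lemma follows. ∎

Now assume $\underline{\dim}_B\Sigma=1$, so that $\#\mathcal I\gtrapprox t$. Fix $\theta>0$ and take $\eta$ from Lemma 8. By (9), the number of $I\in\mathcal I$ with $L_I\le t^{1-\eta/2}$ is $\lessapprox t^{1-\eta/2}$. The remaining intervals have total length $\gtrapprox1$, and $L(E,t)\ge t^{1-\eta}$ on them for large $t$.

Lemma 8 gives $\hat Z\gtrapprox t^{p(1-\eta)-\theta}$. Since $\theta$ is arbitrary and $L\le4t$, (4) yields
$$Z(t)\approx t^p\quad\text{uniformly in }\omega. \tag{13}$$

It remains to check the hypothesis of Proposition 7. Fix $\sigma\in(0,1]$, and put $t'=t^{1+\sigma}$. For $0<\eta<\sigma/2$, let
$$F=\{E\in\Sigma:L(E,t')\ge t't^{-\eta}\}.$$
By (13) at time $t'$ and the bound $L(E,t')\le4t'$, we have $\mu(F)\gtrapprox1$. On $F$, Lemma 2 gives $ct^{1-\eta}\le L(E,t)\le4t$. Hence $F\subset\mathcal G(t,\sigma,\sigma/2)$ for large $t$, and
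$$\int_{\mathcal G}L(E,t)^pd\mu\gtrapprox t^{p(1-\eta)}.$$
Since $\eta$ is arbitrary, Proposition 7 applies and gives $M^p_\omega(t)\approx t^p$. ∎
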